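\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\Cand}{\operatorname{Cand}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Cut}{\textnormal{\textsc{Cut}}}
\newcommand{\Combine}{\textnormal{\textsc{Combine}}}
\allowdisplaybreaks

\title{A Polylogarithmic Approximation for Every Symmetric Norm\\ in Weighted Correlation Clustering}
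\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study correlation clustering on arbitrary weighted graphs, where the objective is a norm of the disagreement vector. The $\ell_1$-norm has an $O(\log n)$-approximation, but for every $p>1$ the best published ratio for the $\ell_p$-norm is polynomial: $\widetilde O(n^{1/2-1/(2p)})$, which matches the integrality gap of the standard relaxation. We give a \emph{polylogarithmic} approximation for \emph{every} monotone symmetric norm, with run-time $n^{O(\log n/\log\log n)}$. In polynomial time the same method gives an $n^{\eps}$-approximation for any fixed $\eps>0$. The algorithm is not told the norm. It outputs polynomially many clusterings, and every clustering of the graph is matched by one of them, up to the approximation factor, in all symmetric norms at once. This yields a weighted counterpart to the all-norms theorem of Davies, Moseley, and Newman. With weights, the best simultaneous ratio can be as large as $\Theta(\sqrt n)$, and we come within a polylogarithmic factor of it on every instance. A polylogarithmic loss is necessary for our main theorem unless \textsf{NP} has randomized quasi-polynomial time algorithms.
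\end{abstract}

\section{Introduction}

Correlation clustering asks for a partition of a set of objects that respects pairwise judgments of similarity. An instance of the weighted problem is a graph $G$ on a set $V$ of $n$ vertices. Each edge $e$ is positive or negative and has a weight $c_e>0$. The graph need not be complete, and a pair of vertices may carry one edge of each sign. Given a partition $\cC$ of $V$ into clusters, the \emph{disagreements} are the positive edges that join different clusters and the negative edges that lie inside a cluster. The \emph{disagreement vector} $y_{\cC}$ records, for each vertex $u$, the total weight $y_{\cC}(u)$ of the disagreements at $u$.

For example, suppose the vertices are records in a database and a classifier compares some pairs of them. A weight is the confidence of a comparison, and most pairs are never compared. Minimizing $\|y_\cC\|_1$ overrules as little evidence as possible in total, but it may overrule all the evidence about one record. Minimizing $\|y_\cC\|_\infty$ protects the worst-off record and ignores the others. The $\ell_2$-norm, or the sum of the $k$ largest entries, takes both concerns into account.

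These objectives were introduced by Puleo and Milenkovic \cite{PM16}, and on unweighted complete graphs they are well understood. Davies, Moseley, and Newman \cite{DMN} showed that there a single clustering is an $O(1)$-approximation for all $\ell_p$-norms, and Cao, Li, and Ye \cite{CLY} extended this to all monotone symmetric norms. Davies, Moseley, and Newman end their paper by asking for a weighted analogue.

On weighted graphs, even one norm has been out of reach. The $\ell_1$-norm has an $O(\log n)$-approximation \cite{CGW05,DEFI06}. For the $\ell_\infty$-norm, Charikar, Gupta, and Schwartz \cite{CGS17} obtained $O(\sqrt n)$. For the $\ell_p$-norm, Kalhan, Makarychev, and Zhou \cite{KMZ19} obtained $O(n^{\frac12-\frac1{2p}}\log^{\frac12+\frac1{2p}}n)$, which is $\widetilde O(n^{1/4})$ for $p=2$. They also proved that their relaxation has an almost matching integrality gap, already for $s$--$t$ cuts. This leaves the following question.

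\begin{center}
\emph{On weighted graphs, is a polynomial loss unavoidable once the objective is not the $\ell_1$-norm,\\ or can \textbf{every} symmetric norm be approximated within a polylogarithmic factor?}
\end{center}

\subsection{Results}

We show that the polynomial loss can be avoided. Let $\Top_k(y)$ be the sum of the $k$ largest entries of $y$. Our run-times omit a factor polynomial in the bit length of the weights.

\begin{theorem}\label{thm:main}
Let $G$ be an instance of weighted correlation clustering on $n$ vertices, and let $\log n\le T\le n$. There is a randomized algorithm with expected run-time $n^{O(\log n/\log T)}$ that returns a list $\cL$ of $\operatorname{poly}(n)$ clusterings with the following property. For every clustering $\cC^*$ of $G$, some $\cC\in\cL$ satisfies
\[
\Top_k(y_\cC)\le \rho\cdot \Top_k(y_{\cC^*})\quad\text{for all }k\in[n],
\qquad\text{where }\rho=O(T^2\log^{12}n).
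\]
\end{theorem}

To optimize a given norm, we return the best clustering in the list.

\begin{corollary}\label{cor:one}
For every monotone symmetric norm of the disagreement vector, given by a value oracle, weighted correlation clustering has a randomized $O(\log^{14}n)$-approximation with run-time $n^{O(\log n/\log\log n)}$. For every fixed $\eps\in(0,1)$, it also has a randomized $O(n^\eps)$-approximation with run-time $n^{O(1/\eps)}$.
\end{corollary}

The polynomial-time bound already improves the exponent in \cite{KMZ19} for every fixed $p>1$. Since $s$--$t$ cut, multiway cut, and multicut are special cases, the corollary applies to them as well.

Next we turn to the all-norms objective. Let $\alpha(G)$ be the least $\alpha$ such that one clustering of $G$ is an $\alpha$-approximation for all monotone symmetric norms. On unweighted complete graphs $\alpha(G)=O(1)$. With weights, its worst-case value is $\Theta(\sqrt n)$, by a simple argument in Appendix~\ref{app:price}. So the meaningful goal is to compete with $\alpha(G)$ on each instance.

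\begin{corollary}\label{cor:all}
Within the run-time of Theorem~\ref{thm:main}, one can find a single clustering that is simultaneously a $\rho^2\alpha(G)$-approximation for all monotone symmetric norms. The same holds, with an extra factor $2$, if both the guarantee and the definition of $\alpha(G)$ are restricted to $\ell_p$-norms.
\end{corollary}

The polylogarithmic ratio in Corollary~\ref{cor:one} is best possible up to its exponent. We prove this in Appendix~\ref{app:hard}.

\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that the $\ell_\infty$-norm objective has no randomized quasi-polynomial time $\log^c n$-approximation, unless every problem in \textsf{NP} has a randomized quasi-polynomial time algorithm.
\end{theorem}

We do not obtain a polylogarithmic ratio in polynomial time. Section~\ref{sec:layered} shows that our relaxation needs $\Omega(\log n/\log\log n)$ levels for such a ratio, which is the number we use.

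\subsection{Related work}

Correlation clustering is due to Bansal, Blum, and Chawla \cite{BBC04}. On general graphs, the $\ell_1$-norm objective is equivalent to multicut \cite{DEFI06}, and it is Unique Games-hard to approximate within any constant \cite{CKKRS}. For the $\ell_\infty$-norm, \textsf{NP}-hardness was known below the factor $2$ \cite{KMZ19}. A recent paper on random subgraphs of complete instances \cite{RSDON} records $2$ and $\widetilde O(\sqrt n)$ as the known lower and upper bounds on general graphs. Much better ratios are known on unweighted complete graphs, namely $5$ for every $\ell_p$-norm \cite{KMZ19}, and on complete graphs whose weights lie in a bounded range \cite{JKMM21}.

We reduce the problem to a multicut problem with many linear budgets. Grouping coordinates into geometric classes and guessing the size of each class is a standard step in minimum-norm optimization \cite{CS19,CLRZ25}. Cuts under many budgets have been studied as a problem of robust optimization \cite{KZ09}.

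The closest work in technique concerns paths. Li, Xu, and Zhang \cite{LXZ24} and Makarychev, Ovsiankin, and Tani \cite{MOT24} approximate shortest paths under many objectives in quasi-polynomial time. They round a lifted relaxation along a recursion of logarithmic depth and bound the moments of each objective by induction. We follow this plan. A path splits at its midpoint into two independent subproblems, whereas a cut in a general graph has no such decomposition. Our main technical contribution is a recursion for cuts.

\section{Preliminaries}

\subsection{Notation}

A norm on $\mathbb R^n$ is \emph{monotone} if $0\le y\le y'$ implies $\|y\|\le\|y'\|$. It is \emph{symmetric} if it is invariant under permutations of the coordinates. We use the following classical consequence of majorization; see \cite{CS19,CLY}.

\begin{fact}\label{fact:fan}
If $y,y'\ge0$ and $\Top_k(y)\le\rho\Top_k(y')$ for all $k$, then $\|y\|\le\rho\|y'\|$ for every monotone symmetric norm.
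\end{fact}

An instance of \emph{budgeted multicut} consists of a graph $H=(W,E)$, a set of \emph{demand pairs} of vertices, and a set of \emph{budgets}. Each budget is a vector $w\in\mathbb R_{\ge0}^E$. A \emph{multicut} is a partition of $W$ that separates every demand pair. Its \emph{load} on $w$ is the total $w$-weight of the edges that join different parts. We would like every load to be at most $1$. Throughout, $M\ge100$ is an upper bound on each of the numbers of vertices, edges, demand pairs, and budgets, and $\ell=\lceil\ln M\rceil$.

We view an edge $uv$ as two \emph{arcs} $(u,v)$ and $(v,u)$, each with the weight of the edge. For $R\subseteq W$, let $\delta(R)$ be the set of arcs $(u,v)$ with $u\in R$ and $v\notin R$. For a set $F$ of arcs, let $w(F)=\sum_{e\in F}w_e$.

\subsection{Summary of work by Kalhan, Makarychev, and Zhou}

The algorithm of \cite{KMZ19} computes a semi-metric $d$ on the vertices. It then draws a random partition of small diameter in which each edge $e$ is cut with probability $O(\log n)\cdot d(e)$. This preserves the expected disagreement of every vertex up to a logarithmic factor. The difficulty is correlation. A vertex may have many short edges that are either all cut or all uncut, and norms other than $\ell_1$ are sensitive to this rare event. Their integrality gap shows that no rounding of $d$ alone can avoid the problem.

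\subsection{Summary of work on exponential shifts}

We use the random shifts of Miller, Peng, and Xu \cite{MPX13}, in the form given in \cite{MPVX15}.

\begin{fact}\label{fact:shift}
Let $x_1,\dots,x_r$ be reals, and let $Z_1,\dots,Z_r$ be independent exponential variables of rate $\beta$. For $\Delta>0$ and an integer $\nu\ge1$, the probability that more than $\nu$ of the values $x_i+Z_i$ are within $\Delta$ of their maximum is at most $(\beta\Delta)^\nu$.
\end{fact}
\begin{proof}
Assume $r>\nu$. Condition on the indices of the $\nu$ largest values and on all the other values, the largest of which we call $z$. The event requires each of the $\nu$ largest values to be at most $z+\Delta$. They are conditionally independent. By memorylessness, each is at most $z+\Delta$ with probability at most $1-\exp(-\beta\Delta)\le\beta\Delta$.
\end{proof}

\subsection{Technical overview}

We strengthen the metric relaxation in the manner of Sherali and Adams \cite{SA90}. The \emph{level-$h$ LP} has a variable $x_\sigma$ for each set $\sigma$ of at most $h+1$ pairs of vertices. It indicates that all pairs in $\sigma$ are separated. We write $\sigma+uv$ for $\sigma\cup\{uv\}$. The constraints are $x_\emptyset=1$, $x_{\{uv\}}=1$ for each demand pair $uv$, and, for each $\sigma$ with $|\sigma|\le h$,
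\begin{align*}
0\le x_{\sigma+uv}&\le x_\sigma &&\text{for all distinct }u,v,\\
x_{\sigma+uv}&\le x_{\sigma+uz}+x_{\sigma+zv} &&\text{for all distinct }u,v,z,\\
\textstyle\sum_{e\in E}w_e\,x_{\sigma+e}&\le x_\sigma &&\text{for all budgets }w.
\end{align*}
The LP has size $M^{O(h)}$, and a multicut with all loads at most $1$ gives a $0/1$ solution.

\begin{definition}
For $|\sigma|\le h$ and $x_\sigma>0$, the \emph{conditional metric} is $d_\sigma(u,v)=x_{\sigma+uv}/x_\sigma$, with $d_\sigma(u,u)=0$.
\end{definition}

Each $d_\sigma$ is a semi-metric with values in $[0,1]$, and $d_\sigma(a,b)=1$ if $ab\in\sigma$. The constraints also give
\begin{align}
\sum_{\text{arcs }e}w_e\,d_\sigma(e)&\le2 &&\text{for every budget }w,\label{eq:budget}\\
d_{\sigma+ab}(u,v)&\le \frac{d_\sigma(u,v)}{d_\sigma(a,b)} &&\text{if }|\sigma|<h\text{ and }d_\sigma(a,b)>0.\label{eq:dom}
\end{align}
The second inequality is $x_{\sigma+uv+ab}\le x_{\sigma+uv}$ divided by $x_{\sigma+ab}$. Most of our work goes into the following rounding theorem.

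\begin{theorem}\label{thm:round}
Let $T\ge40\ell$ and $h=1+\lceil 3\ln M/\ln(T/4)\rceil$. Given a solution to the level-$h$ LP, one can find in expected time $M^{O(h)}$ a multicut whose load on every budget is $O(T^2h^6\ell^6)$.
\end{theorem}

Here is the idea. To separate two vertices at distance $1$, we choose a random annulus of width $1/T$ between them. Let $A$ and $B$ be its two sides. For $a\in A$ and $b\in B$, we can condition on $a$ and $b$ being separated and recursively sample a set $R_{ab}$ that contains $a$ but not $b$. By \eqref{eq:dom}, conditioning stretches an edge by a factor of at most $T$. A short edge meets the annulus with probability about $1/T$. These two factors cancel, while the chance that the edge is still undecided falls by a factor of about $T$.

The set $\bigcup_{a}\bigcap_{b}R_{ab}$ separates $A$ from $B$, but it may inherit cut edges from all the sets $R_{ab}$. We cannot afford even a constant loss in each level of the recursion. We therefore replace each $R_{ab}$ by the average of $N=\operatorname{polylog}M$ independent samples, and we replace union and intersection by maximum and minimum. After adding small random shifts, only $1+O(1/h)$ pairs $(a,b)$ matter to a given arc, in expectation. A random threshold then turns the resulting function back into a set. An edge cut by one sample is cut by the new set with probability about $1/N$.

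The load now behaves like a critical branching process, in which an individual has $N$ children with probability $1/N$ and none otherwise. After $h$ generations such a process has an exponential tail at scale $hN$, although its largest possible size is $N^h$. This is why the losses of the levels add instead of multiplying. Section~\ref{sec:proof} makes this precise with one inductive bound on an exponential moment.

\section{A Special Case: Layered Graphs}\label{sec:layered}

We first examine instances that show why many levels of conditioning are needed. They refine the layered gap instance of \cite{KMZ19}. The proof of Theorem~\ref{thm:main} does not depend on this section.

\begin{proposition}\label{prop:gap}
For all integers $h\ge1$ and $D\ge2$, there is an unweighted multicut instance on at most $3D^{2h+3}$ vertices with the following properties. Every multicut cuts at least $D/8$ edges at some vertex. The level-$h$ LP is feasible when each vertex has a budget of $4h+6$ cut edges.
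\end{proposition}

Thus the integrality gap is $\Omega(n^{1/(2h+3)}/h)$, already for the $\ell_\infty$-norm. So the trade-off between levels and ratio in Theorem~\ref{thm:round} is tight up to constant factors in the number of levels.

\begin{proof}
Let $L=D^{2h+1}$, and take layers $V_0,\dots,V_L$ of $D$ \emph{hubs} each. Join every $u\in V_{i-1}$ to every $v\in V_i$ by a path of length two, with its own midpoint $m_{uv}$. The demand pairs are $V_0\times V_L$.

Suppose a partition cuts fewer than $D/8$ edges at every vertex. Then fewer than $D^2/4$ of the pairs in $V_{i-1}\times V_i$ are separated. Hence each of these two layers has more than $3/4$ of its hubs in one part, and the two parts coincide. It follows that one part meets both $V_0$ and $V_L$, so the partition is not a multicut.

For the LP solution, we color the vertices at random. Draw $I$ uniformly from $\{1,\dots,L\}$. Color the layers before $V_I$ red and the other layers blue. Flip the color of each hub outside $V_0\cup V_L$ with probability $1/D$. If exactly one neighbor of a midpoint was flipped, the midpoint copies that neighbor's color. Otherwise it copies its neighbor in the earlier layer. Finally, flip each midpoint with probability $1/D$. All flips are independent. Let $x_\sigma$ be the probability of the event $\mathcal E_\sigma$ that every pair in $\sigma$ gets two different colors. Only the budget constraints need checking.

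Fix $\sigma$ with $|\sigma|\le h$ and $x_\sigma>0$, and let $U$ be the set of vertices that occur in $\sigma$. Every coloring of $U\setminus(V_0\cup V_L)$ has probability at least $D^{-2h}$. So $x_\sigma\ge D^{-2h}$, and $\Pr[I=i\mid\mathcal E_\sigma]\le D^{2h}/L=1/D$ for every $i$. Let $U'$ consist of the hubs in $U$ and the neighbors of the midpoints in $U$, so $|U'|\le4h$.

Consider an edge from a hub $u$ to the midpoint between $u$ and a hub $v\notin U'$. It is cut only if $I$ falls between the layers of $u$ and $v$, or $v$ is flipped, or the midpoint is flipped. The last two events are independent of $\mathcal E_\sigma$. So the edge is cut with conditional probability at most $3/D$. The conditional expected number of cut edges at $u$ is therefore at most $4h+2D\cdot3/D$. A midpoint has only two edges.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Subsection~\ref{sec:alg} gives the recursive procedure that separates two sets, and Subsections~\ref{sec:cand} and~\ref{sec:load} analyze it. We deduce Theorem~\ref{thm:round} in Subsection~\ref{sec:multicut}. In Subsection~\ref{sec:final} we return to correlation clustering.

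\subsection{The rounding algorithm}\label{sec:alg}

Fix $T$ and $h$ as in Theorem~\ref{thm:round}, and fix a solution to the level-$h$ LP. Until Subsection~\ref{sec:final} we use the parameters
\[
\eps=\frac1{20h},\qquad
\beta=\frac{6\ell}{\eps},\qquad
\gamma=\frac{\eps}{6\beta},\qquad
N=\Big\lceil\frac{4\ell}{\gamma^2}\Big\rceil,\qquad
\nu=2\ell,\qquad
\lambda=\frac{\eps^2}{8T^2N\nu^2}.
\]
Since $h\le2\ell$, we have $1/T\le\eps$. Also $N=O(h^4\ell^3)$ and $1/\lambda=O(T^2h^6\ell^5)$.

The following two procedures call each other. In every call, $x_\sigma>0$ and $|\sigma|+j\le h$.

\begin{algorithm}[$\Cut(\sigma,a,b,j)$]
The input satisfies $ab\in\sigma$. The output is a set that contains $a$ and not $b$.
\begin{enumerate}
\item If $j=0$, return $\{a\}$.
\item Draw $\xi$ uniformly from $[0,1-1/T]$. Let
\[A=\{v:d_\sigma(a,v)\le\xi\},\qquad B=\{v:d_\sigma(a,v)\ge\xi+1/T\}.\]
\item Return $\Combine(\sigma,A,B,j)$.
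\end{enumerate}
\end{algorithm}

\begin{algorithm}[$\Combine(\sigma,A,B,j)$]
Here $j\ge1$, the sets $A$ and $B$ are nonempty, and $d_\sigma(a,b)\ge1/T$ for all $(a,b)\in A\times B$. The output is a set that contains $A$ and is disjoint from $B$.
\begin{enumerate}
\item For each $(a,b)\in A\times B$ and $i\in[N]$, independently sample $R_{ab,i}=\Cut(\sigma+ab,a,b,j-1)$. Let $g_{ab}(v)$ be the fraction of indices $i$ with $v\in R_{ab,i}$.
\item Draw independent exponential \emph{shifts} of rate $\beta$: one shift $Z_a$ for each $a\in A$, and one shift $Z_{ab}$ for each $(a,b)\in A\times B$. Define
\[
\Phi(v)=\max_{a\in A}\Big(Z_a+\min_{b\in B}\big(g_{ab}(v)-Z_{ab}\big)\Big).
\]
\item Draw $\theta$ uniformly from $[\eps,1-\eps]$. Return $R=\big(A\cup\{v:\Phi(v)\ge\theta\}\big)\setminus B$.
\end{enumerate}
\end{algorithm}

In Step 2 of $\Cut$ we have $a\in A$ and $b\in B$. By the triangle inequality, $A$ and $B$ are at distance at least $1/T$. So all calls are valid.

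\subsection{Few pairs matter to each arc}\label{sec:cand}

Fix a call $\Combine(\sigma,A,B,j)$. The pair $(a,b)$ that determines $\Phi$ near an arc depends on the samples. We now confine it to a small set that depends only on the shifts. Let
\[
\bar g_{ab}(v)=\Pr[v\in R_{ab,1}],\qquad
m_a(v)=\min_{b\in B}\big(\bar g_{ab}(v)-Z_{ab}\big).
\]
These quantities are used only in the analysis. For an arc $e=(u,v)$, let $\Cand(e)$ be the set of pairs $(a,b)\in A\times B$ such that
\begin{equation}\label{eq:cand}
Z_a+m_a(u)\ge\max_{a'\in A}\big(Z_{a'}+m_{a'}(u)\big)-2\gamma
\qquad\text{and}\qquad
\bar g_{ab}(v)-Z_{ab}\le m_a(v)+2\gamma .
\end{equation}
Note that the first condition is evaluated at $u$ and the second at $v$.

Call the shifts \emph{good} if all of them are less than $\eps$ and $|\Cand(e)|\le\nu^2$ for every arc $e$. Call the samples \emph{accurate} if $|g_{ab}(v)-\bar g_{ab}(v)|\le\gamma$ for all $a$, $b$, and $v$.

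\begin{lemma}\label{lem:cand}
The following hold.
\begin{enumerate}
\item[(i)] $\E\,|\Cand(e)|\le\exp(\eps)$ for every arc $e$.
\item[(ii)] With probability at least $1-M^{-3}$, the shifts are good and the samples are accurate.
\item[(iii)] If the shifts are good and the samples are accurate, then $R=\{v:\Phi(v)\ge\theta\}$, and every arc $e=(u,v)$ satisfies
\[
\Phi(u)-\Phi(v)\le\frac1N\,\big|\{(a,b,i):(a,b)\in\Cand(e),\ e\in\delta(R_{ab,i})\}\big|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Call $(a,b)$ \emph{exact} if it satisfies \eqref{eq:cand} with $0$ in place of $2\gamma$. Almost surely there is only one exact pair. Suppose $(a,b)\in\Cand(e)$, and increase $Z_{ab}$ by $2\gamma$ and $Z_a$ by $4\gamma$. Then $b$ attains the minimum in $m_a(v)$. The value $m_a(u)$ falls by at most $2\gamma$, so $Z_a+m_a(u)$ rises by at least $2\gamma$. The corresponding values for $a'\ne a$ do not change. Thus $(a,b)$ becomes exact. This translation multiplies the joint density of the shifts by $\exp(-6\beta\gamma)=\exp(-\eps)$. Hence
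\[\Pr[(a,b)\in\Cand(e)]\le\exp(\eps)\Pr[(a,b)\text{ is exact}],\]
and we sum over all pairs.

(ii) There are at most $2M^2$ shifts, and each is at least $\eps$ with probability $\exp(-\beta\eps)\le M^{-6}$.

Next fix $u$, and condition on all the $Z_{ab}$. By Fact~\ref{fact:shift}, more than $\nu$ vertices $a$ satisfy the first condition in \eqref{eq:cand} with probability at most $(2\beta\gamma)^\nu=(\eps/3)^{2\ell}\le M^{-8}$. For fixed $a$ and $v$, the same bound applies to the number of vertices $b$ that satisfy the second condition. If none of these at most $2M^2$ events occurs, then $|\Cand(e)|\le\nu^2$ for all $e$.

By Hoeffding's inequality, the samples are inaccurate with probability at most $2M^3\exp(-2N\gamma^2)\le2M^{-5}$. The total failure probability is at most $2M^{-4}+2M^{-6}+2M^{-5}\le M^{-3}$.

(iii) If $v\in A$, then $g_{vb}(v)=1$ for all $b$, and taking $a=v$ gives $\Phi(v)>1-\eps$. If $v\in B$, then $g_{av}(v)=0$ for all $a$, and taking $b=v$ gives $\Phi(v)<\eps$. So $R=\{v:\Phi(v)\ge\theta\}$.

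Now let $e=(u,v)$. Let $a$ attain the maximum in $\Phi(u)$, and for this $a$ let $b$ minimize $g_{ab}(v)-Z_{ab}$. Since the samples are accurate, $(a,b)\in\Cand(e)$. By the choice of $a$ and $b$,
\[
\Phi(u)\le Z_a+g_{ab}(u)-Z_{ab},\qquad
\Phi(v)\ge Z_a+g_{ab}(v)-Z_{ab}.
\]
Therefore $\Phi(u)-\Phi(v)\le g_{ab}(u)-g_{ab}(v)$. This is at most the fraction of indices $i$ with $e\in\delta(R_{ab,i})$.
\end{proof}

\subsection{Bounding the load}\label{sec:load}

The sets returned at the bottom of the recursion may have large load. We therefore attach to each call a random set $F$ of \emph{paid} arcs, again only for the analysis. We show that the weight of $F$ has an exponential tail, and that unpaid cut arcs die out as we go up the recursion. For $0\le j\le h$, let
\[
\kappa_j=\frac{2T}{\eps}\exp(9\eps j),\qquad
\varphi_j=\Big(\frac4T\Big)^j+M^{-3}.
\]
Since $9\eps h<\ln2$, we have $\kappa_j\le4T/\eps$.

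\begin{lemma}\label{lem:cut}
For every call $\Cut(\sigma,a,b,j)$ with output $R$, there is a set $F$ of arcs, determined by the random choices of the call, such that for every arc $e$ and every budget $w$,
\begin{align}
\E\big[\one[e\in F]\exp(\lambda w(F))\big]&\le\kappa_j\,d_\sigma(e),\label{eq:moment}\\
\Pr[e\in\delta(R)\setminus F]&\le\varphi_j.\label{eq:unpaid}
\end{align}
\end{lemma}

The proof is by induction on $j$, and the next lemma is its main step. In a call $\Combine(\sigma,A,B,j)$, say that an arc $(u,v)$ is \emph{live} if $u\notin B$ and $v\notin A$. Every arc of $\delta(R)$ is live.

\begin{lemma}\label{lem:combine}
Suppose Lemma~\ref{lem:cut} holds for $j-1$. For every call $\Combine(\sigma,A,B,j)$ with output $R$, there is a set $F$ of live arcs, determined by the random choices of the call, such that for every arc $e$ and every budget $w$:
\begin{enumerate}
\item[(a)] $\E[\exp(\lambda w(F))]\le\exp(\eps)$;
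\item[(b)] $\E[\one[e\in F]\exp(\lambda w(F))]\le\exp(5\eps)\,\kappa_{j-1}\,T\,d_\sigma(e)$;
\item[(c)] $\Pr[e\in\delta(R)\setminus F]\le2\varphi_{j-1}+M^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\pi$ for a pair in $A\times B$, and $F_{\pi,i}$ for the paid set of the sample $R_{\pi,i}$. Since $d_\sigma(\pi)\ge1/T$, inequalities \eqref{eq:moment} and \eqref{eq:dom} give
\begin{equation}\label{eq:child}
\E\big[\one[e\in F_{\pi,i}]\exp(\lambda w(F_{\pi,i}))\big]\le\kappa_{j-1}T\,d_\sigma(e).
\end{equation}
For an arc $e$, define
\begin{align*}
P_e&=|\{(\pi,i):\pi\in\Cand(e),\ e\in F_{\pi,i}\}|,\\
U_e&=|\{(\pi,i):\pi\in\Cand(e),\ e\in\delta(R_{\pi,i})\setminus F_{\pi,i}\}|.
\end{align*}
If the shifts are not good, let $F=\emptyset$. Otherwise let
\[
F=\big\{\text{live arcs }e=(u,v):\ \Phi(v)<\theta\le\Phi(v)+P_e/N\big\}.
\]

\paragraph{Proof of (a).} Fix a budget $w$ and a good vector $Z$ of shifts. This fixes all the sets $\Cand(e)$, and the samples remain independent with their original distributions. Let
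\[
X_{\pi,i}=\sum_{e\in F_{\pi,i}:\ \pi\in\Cand(e)}w_e,
\qquad
X=\sum_{\pi,i}X_{\pi,i}.
\]
Every $e\in F$ has $P_e\ge1$. So $w(F)\le X$, whatever the value of $\theta$. We use $\exp(z)\le1+z\exp(z)$, then $X_{\pi,i}\le w(F_{\pi,i})$, and then \eqref{eq:child}, to get
\[
\E[\exp(\lambda X_{\pi,i})\mid Z]
\le1+\lambda\,\E\big[X_{\pi,i}\exp(\lambda w(F_{\pi,i}))\mid Z\big]
\le1+\lambda\kappa_{j-1}T\sum_{e:\ \pi\in\Cand(e)}w_e\,d_\sigma(e).
\]
Each arc occurs in the last sum for at most $N\nu^2$ choices of $(\pi,i)$. By \eqref{eq:budget} and the choice of $\lambda$,
\begin{equation}\label{eq:product}
\prod_{\pi,i}\E[\exp(\lambda X_{\pi,i})\mid Z]
\le\exp\big(2\lambda\kappa_{j-1}TN\nu^2\big)\le\exp(\eps).
\end{equation}
The left side equals $\E[\exp(\lambda X)\mid Z]$. Since $F=\emptyset$ when the shifts are not good, this proves (a).

\paragraph{Proof of (b).} Keep a good $Z$ fixed. Given the samples, $e\in F$ holds with probability at most $P_e/(N(1-2\eps))$ over $\theta$. The variable $X$ does not depend on $\theta$, so
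\[
\E\big[\one[e\in F]\exp(\lambda w(F))\mid Z\big]
\le\frac1{N(1-2\eps)}\sum_{\pi\in\Cand(e)}\sum_{i=1}^N
\E\big[\one[e\in F_{\pi,i}]\exp(\lambda X)\mid Z\big].
\]
Each expectation on the right factors over the samples. The factor for $(\pi,i)$ is at most $\kappa_{j-1}Td_\sigma(e)$ by \eqref{eq:child}. The product of the other factors is at most $\exp(\eps)$, because every factor in \eqref{eq:product} is at least $1$. So the right side is at most
\[
\frac{\exp(\eps)}{1-2\eps}\,|\Cand(e)|\,\kappa_{j-1}T\,d_\sigma(e).
\]
Now average over $Z$, using Lemma~\ref{lem:cand}(i) and $1/(1-2\eps)\le\exp(3\eps)$.

\paragraph{Proof of (c).} Suppose that the shifts are good, the samples are accurate, and $e=(u,v)\in\delta(R)\setminus F$. By Lemma~\ref{lem:cand}(iii),
\[\Phi(v)<\theta\le\Phi(u)\le\Phi(v)+(P_e+U_e)/N.\]
Since $e$ is live and not in $F$, we also have $\theta>\Phi(v)+P_e/N$. Thus $\theta$ lies in an interval of length $U_e/N$ that is determined by the shifts and the samples. The shifts are independent of the samples, so $\E\,U_e\le N\varphi_{j-1}\E\,|\Cand(e)|$. By parts (i) and (ii) of Lemma~\ref{lem:cand},
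\[
\Pr[e\in\delta(R)\setminus F]\le\frac{\exp(\eps)}{1-2\eps}\,\varphi_{j-1}+M^{-3}\le2\varphi_{j-1}+M^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Call an arc \emph{long} if $d_\sigma(e)\ge\eps/T$, and \emph{short} otherwise. Let $F^{\mathrm{long}}$ be the set of long arcs. By \eqref{eq:budget}, $w(F^{\mathrm{long}})\le2T/\eps$, so $\lambda w(F^{\mathrm{long}})\le\eps$.

If $j=0$, let $F'=\emptyset$. If $j\ge1$, let $F'$ be the set that Lemma~\ref{lem:combine} gives for the call in Step 3; that lemma applies by induction. We take $F=F^{\mathrm{long}}\cup F'$.

\paragraph{Case 1:} \emph{$e$ is long.} Then $e\in F$, so \eqref{eq:unpaid} holds. By Lemma~\ref{lem:combine}(a), the left side of \eqref{eq:moment} is at most $\exp(2\eps)\le2\le\kappa_jd_\sigma(e)$.

\paragraph{Case 2:} \emph{$e$ is short and $j=0$.} Then $e\notin F$ and $\varphi_0\ge1$, so both inequalities hold.

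\paragraph{Case 3:} \emph{$e=(u,v)$ is short and $j\ge1$.} The arc is live only if $d_\sigma(a,u)-1/T<\xi<d_\sigma(a,v)$. Hence
\[
\Pr[e\text{ is live}]\le\frac{1/T+d_\sigma(e)}{1-1/T}\le\frac{1+\eps}{T(1-\eps)}\le\frac{\exp(3\eps)}{T}.
\]
If $e$ is not live, it belongs to neither $F$ nor $\delta(R)$. We condition on $\xi$ and apply Lemma~\ref{lem:combine}(b), which gives
\[
\E\big[\one[e\in F]\exp(\lambda w(F))\big]
\le\exp(\eps)\cdot\frac{\exp(3\eps)}{T}\cdot\exp(5\eps)\,\kappa_{j-1}T\,d_\sigma(e)
=\kappa_j\,d_\sigma(e).
\]
In the same way, Lemma~\ref{lem:combine}(c) gives
\[
\Pr[e\in\delta(R)\setminus F]\le\frac2T\big(2\varphi_{j-1}+M^{-3}\big)
=\Big(\frac4T\Big)^j+\frac6T\,M^{-3}\le\varphi_j.\qedhere
\]
\end{proof}

\subsection{Separating all demand pairs}\label{sec:multicut}

A standard padded decomposition reduces multicut to $O(\log M)$ calls to $\Combine$.

\begin{lemma}\label{lem:padded}
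In polynomial time one can sample sets $A,B\subseteq W$ such that $d_\emptyset(a,b)\ge1/T$ for all $(a,b)\in A\times B$, and each demand pair has one vertex in $A$ and the other in $B$ with probability at least $1/3$.
\end{lemma}

\begin{proof}
Write $d=d_\emptyset$. Give each $z\in W$ an independent exponential shift $Y_z$ of rate $4\ell$. The \emph{center} of $v$ is the vertex $z$ that maximizes $Y_z-d(z,v)$. Call $v$ \emph{safe} if the maximum exceeds all the other values by more than $1/T$. Color each center red or blue, uniformly and independently. Let $A$ and $B$ be the safe vertices with red and blue centers, respectively.

If $u$ and $v$ are safe and have different centers, then adding their two margins and using the triangle inequality gives $2d(u,v)>2/T$. By Fact~\ref{fact:shift}, a vertex is unsafe with probability at most $4\ell/T\le1/10$. With probability at least $1-1/M$, all shifts are less than $1/2$. In that case every vertex is at distance less than $1/2$ from its center, so the two vertices of a demand pair have different centers. The probability in the lemma is therefore at least $\frac12(1-\frac15-\frac1M)\ge\frac13$.
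\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
Perform $6\ell$ independent rounds. In round $r$, sample $A$ and $B$ by Lemma~\ref{lem:padded}, let $R_r=\Combine(\emptyset,A,B,h)$, and let $F_r$ be its paid set from Lemma~\ref{lem:combine}. If $A$ or $B$ is empty, let $R_r$ and $F_r$ be empty. Output the common refinement of the partitions $\{R_r,W\setminus R_r\}$. Its load on $w$ is at most $\sum_rw(\delta(R_r))$. We consider three bad events.
\begin{itemize}
\item Some demand pair is not separated. This has probability at most $M(2/3)^{6\ell}\le1/M$.
\item Some $\delta(R_r)$ is not contained in $F_r$. The choice of $h$ gives $\varphi_{h-1}\le2M^{-3}$. By Lemma~\ref{lem:combine}(c), this event has probability at most $6\ell\cdot2M\cdot5M^{-3}\le1/10$.
\item Some budget has $\sum_rw(F_r)>3\ell/\lambda$. By Lemma~\ref{lem:combine}(a) and Markov's inequality, this has probability at most $M\exp(6\ell\eps-3\ell)\le1/M$.
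\end{itemize}
So with probability at least $1/2$, the output is a multicut with all loads at most $3\ell/\lambda=O(T^2h^6\ell^6)$. We check this and repeat until it holds. The recursion has depth $h$, and each call to $\Combine$ makes at most $M^2N$ calls. So one attempt takes time $M^{O(h)}$.\footnote{The continuous random variables are used only in comparisons. Sampling each with polynomially many bits changes the success probability negligibly.}
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollaries \ref{cor:one} and \ref{cor:all}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first put in $\cL$ the partition into connected components of the positive edges. It has no disagreements whenever some clustering has none. It remains to handle clusterings $\cC^*$ whose disagreement vector $y^*$ is nonzero.

\paragraph{Profiles.} Let $J=\lceil\log_2n\rceil$. Let $\tau$ be the power of two with $\tau/2<\|y^*\|_\infty\le\tau$, and put $\tau_j=2^{-j}\tau$. A vertex $u$ has \emph{class} $j\in\{0,\dots,J-1\}$ if $\tau_j/2<y^*(u)\le\tau_j$, and class $J$ if $y^*(u)\le\tau_J$. For $j<J$, let $m_j\ge1$ be the number of vertices with $y^*(u)>\tau_j/2$, and let $n_j$ be $m_j$ rounded up to a power of two. Let $n_J=n$. The \emph{profile} of $\cC^*$ is $(\tau,n_0,\dots,n_J)$.

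If $e$ is a heaviest disagreement of $\cC^*$, then $c_e\le\tau\le4nc_e$. The sequence $n_0,\dots,n_{J-1}$ is nondecreasing and takes values in $\{1,2,4,\dots,2^J\}$, so it has at most $\binom{2J}{J}\le4n^2$ possibilities. We can thus enumerate a polynomial-size set that contains every profile.

\paragraph{The multicut instance of a profile.} Replace each edge $e=uv$ of $G$ by a path of $(J+1)^2$ edges that starts at $u$. If $e$ is positive, the path ends at $v$. If $e$ is negative, it ends at a new vertex $v_e$, and $\{v_e,v\}$ is a demand pair. Label the edges of the path by the pairs $(j,j')\in\{0,\dots,J\}^2$. Cutting the edge labeled $(j,j')$ charges $c_e$ to $u$ in class $j$, and charges $c_e$ to $v$ in class $j'$. Let $z_j(u)$ be the total charge to $u$ in class $j$. After scaling the right sides to $1$, the budgets are
\begin{equation}\label{eq:classes}
z_j(u)\le\tau_j\quad\text{for all }u\text{ and }j,
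\qquad\qquad
\sum_{u\in V}z_j(u)\le n_j\tau_j\quad\text{for all }j.
\end{equation}
This instance depends only on $G$ and the profile, and we may take $M=O(n^2\log^2n)$. For each enumerated profile whose LP is feasible, we apply Theorem~\ref{thm:round} with parameter $\max\{T,40\ell\}=O(T)$. We restrict the resulting multicut to $V$ and add it to $\cL$. The expected run-time is $n^{O(\log n/\log T)}$.

\paragraph{Feasibility.} Consider the profile of $\cC^*$. For each disagreement $uv$ of $\cC^*$, delete the path edge labeled by the classes of $u$ and $v$. In the remaining graph, two vertices of $V$ are connected only if they share a cluster of $\cC^*$. For a negative edge $e=uv$, the vertex $v_e$ reaches $V$ only through $u$, and only if $u$ and $v$ lie in different clusters. So the connected components form a multicut. Each vertex $u$ is charged at most $y^*(u)$, all in its own class, and class $j$ has at most $n_j$ vertices. Hence \eqref{eq:classes} holds, and the LP is feasible.

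\paragraph{The guarantee.} The multicut found for this profile satisfies \eqref{eq:classes} up to a factor $\rho_0=O(T^2\log^{12}n)$. Let $\cC$ be its restriction to $V$. If $e$ is a disagreement of $\cC$, of either sign, then the two ends of its path lie in different parts, so some edge of the path is cut. Therefore $y_\cC\le\sum_jz_j$, and
\[
\Top_k(y_\cC)\le\sum_{j=0}^J\Top_k(z_j)\le\rho_0\sum_{j=0}^J\tau_j\min\{k,n_j\}.
\]
The term $j=J$ is at most $\tau\le2\Top_k(y^*)$. For the other terms, let $S$ index the $k$ largest entries of $y^*$. Then
\[
\sum_{j<J}\tau_j\min\{k,n_j\}
\le2\sum_{j<J}\tau_j\min\{k,m_j\}
=2\sum_{u\in S}\ \sum_{j<J:\ \tau_j<2y^*(u)}\tau_j
\le8\Top_k(y^*).
\]
The theorem follows with $\rho=10\rho_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
Apply Theorem~\ref{thm:main} and Fact~\ref{fact:fan} with $\cC^*$ optimal for the given norm. The member of $\cL$ of least norm is then a $\rho$-approximation. Take $T=\log n$ for the first claim and $T=n^{\eps/3}$ for the second.
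\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $\OPT_k$ be the least value of $\Top_k(y_\cC)$ over all clusterings, and let $\OPT'_k$ be the least value over $\cL$. Then $\OPT_k\le\OPT'_k\le\rho\,\OPT_k$. We may assume these values are positive, since otherwise $\cL$ contains a clustering with no disagreements.

Return the $\cC\in\cL$ that minimizes $\max_k\Top_k(y_\cC)/\OPT'_k$. Applying Theorem~\ref{thm:main} to a clustering that attains $\alpha(G)$ shows that this minimum is at most $\rho\alpha(G)$. So $\Top_k(y_\cC)\le\rho^2\alpha(G)\OPT_k$ for all $k$, and Fact~\ref{fact:fan} gives the first claim.

For the second claim, make the same selection using the $\ell_p$-norms with $1/p\in\{0,1/J,2/J,\dots,1\}$. For every $q\ge1$, one of these satisfies $\|y\|_q\le\|y\|_p\le2\|y\|_q$ for all $y$.
\end{proof}

\section{Conclusion}

On arbitrary weighted graphs, every monotone symmetric norm of the disagreement vector can be approximated within a polylogarithmic factor in quasi-polynomial time, and so can the best simultaneous ratio for all of them. The polynomial ratios known before reflect a weakness of the metric relaxation, which conditioning removes.

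The main question left open is whether a polylogarithmic ratio is possible in polynomial time. By Proposition~\ref{prop:gap}, a constant number of levels of our LP will not give one.

We also made no effort to optimize the exponent $14$. It would be interesting to know whether the $\ell_2$-norm admits the same $O(\log n)$ ratio as the $\ell_1$-norm.

\appendix

\section{The Worst-Case Simultaneous Ratio}\label{app:price}

\begin{proposition}
Every weighted instance has $\alpha(G)\le\lceil\sqrt n\,\rceil$. There are instances on which every clustering loses a factor $\Omega(\sqrt n)$ in the $\ell_1$-norm or in the $\ell_\infty$-norm.
\end{proposition}

\begin{proof}
Let $r=\lceil\sqrt n\,\rceil$. Let $y$ be a disagreement vector that minimizes $\Top_r$, and let $y'$ be any disagreement vector. For $k\le r$ we have $\Top_k(y)\le\Top_r(y')\le r\Top_k(y')$. For $k>r$ we have $\Top_k(y)\le\frac kr\Top_r(y')\le r\Top_k(y')$. Fact~\ref{fact:fan} gives the upper bound.

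For the lower bound, take vertices $s$, $s'$, $t$, and $u_i,v_i$ for $i\in[m]$. Add a positive edge $ss'$ of weight $\sqrt m$, and positive edges $u_iv_i$ of weight $1$. Add positive edges $s'u_i$ and $v_it$ and a negative edge $st$, all of weight $m$. Cutting only $ss'$ gives $\ell_1$-norm $2\sqrt m$. Cutting only the edges $u_iv_i$ gives $\ell_\infty$-norm $1$. Every clustering either has a disagreement of weight at least $\sqrt m$ or cuts all the edges $u_iv_i$. So it has $\ell_\infty$-norm at least $\sqrt m$ or $\ell_1$-norm at least $2m$.
\end{proof}

\section{Hardness of Approximation}\label{app:hard}

We use a long-code reduction of the kind common for promise constraint satisfaction \cite{AGH17}, together with Nisan's bound on certificates in terms of block sensitivity \cite{Nisan}.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
A Label Cover instance is a bipartite graph with a label set $\Sigma_z$ for each vertex $z$ and a map $\pi_{uv}:\Sigma_u\to\Sigma_v$ for each edge $uv$, where $u$ is on the left. A labeling satisfies $uv$ if $\pi_{uv}$ maps the label of $u$ to the label of $v$. By \cite{ALMSS,Raz}, there is a constant $c_0\in(0,1)$ such that, for every $r$, a 3SAT formula of size $m$ can be turned in time $m^{O(r)}$ into an instance with label sets of size at most $7^r$ and the following gap. If the formula is satisfiable, some labeling satisfies all edges. Otherwise no labeling satisfies more than a $2^{-c_0r}$ fraction of them. Let $r=\lceil\log_7\log m\rceil$ and $q=\lfloor2^{c_0r/5}\rfloor$.

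To \emph{tie} two vertices means to join them by a positive edge of weight $q+1$. Create vertices $s$ and $t$, joined by a negative edge of weight $q+1$. Create a vertex $(z,S)$ for each $z$ and each $S\subseteq\Sigma_z$. Then add the following.
\begin{itemize}
\item For each $z$, tie $(z,\emptyset)$ to $s$, and tie $(z,\Sigma_z)$ to $t$.
\item For each edge $uv$ and each $S\subseteq\Sigma_v$, tie $(v,S)$ to $(u,\pi_{uv}^{-1}(S))$.
\item For each $(z,S)$ and all pairwise disjoint nonempty sets $B_0,\dots,B_q\subseteq\Sigma_z$, add a star on new vertices with $q+1$ positive edges of weight $1$. Tie its center to $(z,S)$, and tie leaf $i$ to $(z,S\triangle B_i)$.
\end{itemize}
The graph has $n=m^{O(\log\log m)}$ vertices, so $q\ge\log^cn$ for some constant $c>0$ and all large $m$.

Suppose a labeling satisfies all edges. Put $(z,S)$ with $t$ if $S$ contains the label of $z$, and with $s$ otherwise. Put each star vertex with the vertex to which it is tied. The only disagreements are star edges. Each star has at most one, because the sets $B_i$ are disjoint. So the $\ell_\infty$-norm is at most $1$.

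Conversely, suppose a clustering has $\ell_\infty$-norm at most $q$. Then it respects all ties and separates $s$ from $t$. Let $f_z(S)=1$ if $(z,S)$ is in the cluster of $t$, and $f_z(S)=0$ otherwise. Because of the stars, at any $S$ there are at most $q$ disjoint sets $B$ with $f_z(S\triangle B)\ne f_z(S)$.

Consider the inclusion-minimal sets on which $f_z=1$. They are nonempty. Each has size at most $q$, since removing any one element changes $f_z$. A maximal disjoint family of them has at most $q$ members, since $f_z(\emptyset)=0$. Its union $P_z$ has size at most $q^2$ and meets every $S$ with $f_z(S)=1$. Let $Q_z$ be any one of the minimal sets.

For each edge $uv$ we have $f_u(\pi_{uv}^{-1}(Q_v))=f_v(Q_v)=1$. So some label in $P_u$ maps into $Q_v$. Label each left vertex $u$ uniformly from $P_u$, and each right vertex $v$ uniformly from $Q_v$. Every edge is satisfied with probability at least $q^{-3}>2^{-c_0r}$, so the formula is satisfiable. A quasi-polynomial time $q$-approximation would therefore decide 3SAT in quasi-polynomial time.
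\end{proof}

\end{document}
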